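\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\GC}{\Gamma_{\C}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\title{Reflection relations and the Lukyanov--Zamolodchikov formula\\
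for the massless sine-Gordon model below the free fermion point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lukyanov--Zamolodchikov formula for the one-point functions of the
infinite-volume massless sine-Gordon model, for every $\beta\in(0,4\pi)$ and every
complex charge in the conjectured strip, including the prefactor. It is a special
case of an exact formula for the one-point function at the tip of a cone of arbitrary angle.

We derive the reflection relation of Fateev--Lukyanov--Zamolodchikov--Zamolodchikov
from the path integral, by combining a duality of Coulomb integrals with screening and
negative dependence for the Coulomb gas. This relation determines the one-point function
up to a periodic factor. Total positivity shows that the factor is extremely close to $1$
on thin cones, and a quasianalyticity argument in the cone angle shows that it equals $1$.
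\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The massless sine-Gordon model is the Euclidean field theory with formal density
\begin{equation}\label{e:path}
\exp\Big[-\frac12\int_{\R^2}|\nabla\varphi|^2\,dx+2z\int_{\R^2}\wick{\cos(\sqrt\beta\varphi)}\,dx\Big],
\qquad \beta\in(0,8\pi),\quad z>0 .
\end{equation}
It is the basic example of an integrable quantum field theory, and it is equivalent to
the two-component Coulomb gas. One of the central predictions for it is the formula of
Lukyanov and Zamolodchikov \cite{LZ} for the expectation of $\wick{e^{i\sqrt{4\pi}\alpha\varphi}}$.
This expectation is a fractional power of $z$, so perturbation theory in $z$ does not see it.
It links the short-distance normalization of the exponential fields to their
long-distance behavior, and it normalizes their form factors.

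The formula was guessed in \cite{LZ} from the limit $\beta\to0$ and from the free fermion
point $\beta=4\pi$. Fateev, Lukyanov, Zamolodchikov, and Zamolodchikov \cite{FLZZ1,FLZZ2}
then observed that it is the minimal solution of a \emph{reflection relation} suggested by
Liouville theory. Both the relation and the minimality remained hypotheses.
Bauerschmidt, Mason, and Webb \cite{BMW} proved the formula at $\beta=4\pi$, for
$\alpha\in(-\frac12,\frac12)$, using twisted Dirac operators. For general $\beta$ they
singled out already the positivity of the one-point function as an important problem.

We prove the formula for all $\beta\in(0,4\pi)$, which is the whole attractive regime.
In this range the model is not a free fermion theory. The proof does not use the Bethe
ansatz or any information on the particle spectrum.

\subsection{The massless sine-Gordon measure and main result}

Let $\varphi_\epsilon(x)$ be the average of $\varphi$ over the circle of radius $\epsilon$
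about $x$. Inside expectations we set
\[
\wick{e^{i\sqrt{4\pi}\alpha\varphi(x)}}
=\lim_{\epsilon\to0}\epsilon^{-\alpha^2}e^{i\sqrt{4\pi}\alpha\varphi_\epsilon(x)} .
\]
The free two-point function is then exactly $|x-y|^{-2\alpha^2}$, which is the normalization
of \cite{LZ}. The cosine in \eqref{e:path} is normalized in the same way. Our $z$ is therefore
$(2e^{-\gamma_E/2})^{\beta/4\pi}$ times that of \cite{BMW}, where $\gamma_E$ is Euler's constant.

Restrict the cosine to a bounded set $\Lambda$. By correlation inequalities, the law of
$\varphi$ modulo constants has a Euclidean invariant limit as $\Lambda\uparrow\R^2$;
see \cite{FP} and \cite[Section~2.1]{BMW}. The next proposition fixes the constant.

\begin{proposition}\label{p:measure}
Let $\beta\in(0,4\pi)$ and $z>0$. As $R\to\infty$, the field $\varphi-\varphi_R(0)$,
tested against any function in $C_c^\infty(\R^2)$, converges in $L^2$. The law of the limit
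is Euclidean invariant, symmetric under $\varphi\mapsto-\varphi$, and mixing.
\end{proposition}

These are the properties that single out the measure in \cite{BMW}. We denote its
expectation by $\avg{\cdot}_{\SG(\beta,z)}$.

\begin{theorem}\label{t:LZ}
Let $\beta\in(0,4\pi)$, $z>0$, and $\alpha\in\C$ with $|\re\alpha|<\sqrt{4\pi/\beta}$. Then
\begin{multline}\label{e:LZ}
\avg{\wick{e^{i\sqrt{4\pi}\alpha\varphi(0)}}}_{\SG(\beta,z)}
=\Bigg(\frac{\pi z\,\Gamma(1-\frac\beta{8\pi})}{\Gamma(\frac\beta{8\pi})}\Bigg)^{\frac{\alpha^2}{2-\beta/4\pi}}\\
\times\exp\Bigg(\int_0^\infty\frac{dt}t\Bigg[
\frac{\sinh^2(\sqrt{\beta/4\pi}\,\alpha t)}
{2\sinh(\frac{\beta}{8\pi}t)\sinh(t)\cosh((1-\frac\beta{8\pi})t)}-\alpha^2e^{-2t}\Bigg]\Bigg).
\end{multline}
\end{theorem}

This is the conjecture of \cite{LZ}, with the soliton mass expressed through $z$ by the
relation of \cite{Zam}. In the Coulomb gas, \eqref{e:LZ} gives the excess chemical potential
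of a guest charge of any admissible size, as predicted in \cite{Samaj}.

\begin{corollary}\label{c:two}
For real $\alpha$ as above,
$\avg{\wick{e^{i\sqrt{4\pi}\alpha\varphi(x)}}\wick{e^{-i\sqrt{4\pi}\alpha\varphi(0)}}}_{\SG(\beta,z)}$
converges to the square of \eqref{e:LZ} as $|x|\to\infty$.
\end{corollary}

\begin{remark}
The conjecture extends to $\beta<8\pi$, and we do not prove it for $\beta>4\pi$. The assumption
$\beta<4\pi$ is used for ultraviolet stability and, more essentially, in Section~\ref{s:rep}.
We make no claim about the particle masses.
\end{remark}

\subsection{Cones and the reflection relation}

From now on we use the variables
\[
g=\frac\beta{4\pi}\in(0,1),\qquad \gamma=\frac g2,\qquad \phi=\sqrt\beta\varphi,\qquad a=\frac\alpha{\sqrt g}.
\]
The map $x=e^{t+i\theta}$ identifies the punctured plane with the cylinder
$\R\times(\R/2\pi\Z)$. It turns a planar coupling, or \emph{activity}, $z$ into $ze^{(2-g)t}$.
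The activity $e^{\kappa t}$, with $\kappa>0$, thus describes the model on a flat cone of angle
$2\pi\kappa/(2-g)$. Let $\bar\phi(t)$ be the average of $\phi$ over the ring at height $t$.
A charge $a$ at the tip, compensated on the ring $s$, is the insertion
\begin{equation}\label{e:V}
\cV_a(s)=\lim_{S\to\infty}e^{ga^2S}e^{ia(\bar\phi(-S)-\bar\phi(s))}.
\end{equation}
Let $G^{(d)}_\kappa(a)$ be the expectation of $\cV_a(d/\kappa)$ for the activity
$e^{\kappa t}\1_{t\le d/\kappa}$. The \emph{cone amplitude} is
\[
G_\kappa(a)=\lim_{d\to\infty}G^{(d)}_\kappa(a),\qquad
|\re a|<\tfrac12+\omega,\qquad \omega=\frac{\kappa}{2g}.
\]

\begin{theorem}\label{t:cone}
For all $g\in(0,1)$ and $\kappa>0$, the limit exists in this strip and equals $G^*_\kappa(a)$, where
\begin{equation}\label{e:cone}
\log G^*_\kappa(a)=\frac{ga^2}\kappa\log\frac{\pi\Gamma(1-\gamma)}{\Gamma(\gamma)}
+\int_0^\infty\frac{dt}t\Big[(\coth\gamma t-\coth t)\frac{\sinh^2(gat)}{\sinh\kappa t}
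-\frac{g(2-g)a^2}{\kappa}e^{-2t}\Big].
\end{equation}
\end{theorem}

Theorem~\ref{t:LZ} is the case $\kappa=2-g$, but our proof of it needs all thinner cones.
The exact input is the following reflection relation.

\begin{theorem}\label{t:refl}
For all $\kappa>0$ and $|\re p|<\frac12$ one has $G_\kappa(\omega+p)=R(p)\,G_\kappa(\omega-p)$, where
\begin{equation}\label{e:R}
R(p)=\Big(\frac{\pi\Gamma(1-\gamma)}{\gamma^2\Gamma(\gamma)}\Big)^{2p}
\frac{\Gamma(1-2p)\Gamma(1+gp)}{\Gamma(1+2p)\Gamma(1-gp)} .
\end{equation}
\end{theorem}

The function $G^*_\kappa$ satisfies the same relation. This follows from
$\sinh^2(x+y)-\sinh^2(x-y)=\sinh2x\sinh2y$ and Malmst\'en's formula
\[
\log\frac{\Gamma(1-x)}{\Gamma(1+x)}=\int_0^\infty\frac{dt}t\big[(\coth t-1)\sinh 2xt-2xe^{-2t}\big].
\]
Since both functions are even, $G_\kappa/G^*_\kappa$ has period $2\omega$. The minimality
hypothesis of \cite{FLZZ1,FLZZ2} is the statement that this periodic function is $1$.

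\subsection{Further references}

\paragraph{Sine-Gordon model}
Ultraviolet stability for $\beta<4\pi$ goes back to Fr\"ohlich \cite{Fro}, and
\cite{Vihko} is a recent treatment of the massless model. Debye screening is known for small
$\beta$ \cite{BF,Yang}, and the infinite-volume measure at $\beta=4\pi$ was constructed in \cite{BW}.

\paragraph{Exact predictions}
Formula \eqref{e:LZ} has been checked perturbatively, for example in \cite{MPS}. Ratios of
one-point functions are treated by the fermionic basis in \cite{JMS}, and form factors of the
exponentials by the bootstrap in \cite{KS}. Those approaches do not start from the measure \eqref{e:path}.

\paragraph{Methods}
Section~\ref{s:rep} proves a result of Lee--Yang type, analogous to those for plane rotators
\cite{Dun,LS}, and uses the theory of stable polynomials \cite{BBL}.
Section~\ref{s:refl} rests on an integral identity of Baseilhac and Fateev \cite{BaF}, applied
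recursively as by Fateev and Litvinov \cite{FL}. Obtaining a shift equation from a degenerate
insertion, here a half charge, is Teschner's idea \cite{Tes}.
Section~\ref{s:cont} is modeled on Gonchar's quasianalytic classes, defined by rational
approximation \cite{Gon}.

\subsection{Outline}

\paragraph{Part I (Sections~\ref{s:back}--\ref{s:cone})}
We prove that large-scale fluctuations decay at a polynomial rate and that like charges are
negatively correlated. It follows that the cone amplitudes exist. It also follows that, on two
large cones glued along their bases, charges at the two tips become independent.

\paragraph{Part II (Sections~\ref{s:refl}--\ref{s:main})}
On the glued cones, a shift of the tip charges makes the activity of the negative charges
constant. Integrating out these charges gives an exact finite-volume identity, and Part~I turns
it into Theorem~\ref{t:refl}. Section~\ref{s:thin} shows that the periodic factor is
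$1+O(\exp(-\kappa^{-K}))$ for every $K$ as $\kappa\to0$. Section~\ref{s:cont} shows that such fast
convergence forces it to be $1$ for all $\kappa$.

\subsection{Notation}

Constants $c,C,\delta>0$ depend on $g$ and may change from line to line. We write
$\Delta(x)=\prod_{i<j}(x_i-x_j)$ and $\GC(x)=\Gamma(x)/\Gamma(1-x)$.
The symbol $\E$ refers to the free field with action $\frac1{2\beta}\int|\nabla\phi|^2$, with
additive constant uniform modulo $2\pi$ unless there is a Dirichlet boundary. On the cylinder,
$\bar\phi$ is then a Brownian motion with variance $2g$ per unit time, independent of
$\phi^\perp=\phi-\bar\phi$.

\section{Background on the sine-Gordon measure}\label{s:back}

We work on the plane, on the cylinder, or on a rectangle with Neumann boundary conditions.
An activity is a bounded piecewise continuous function $z\ge0$ that has compact support or,
on the cylinder, decays exponentially. The interaction $V=2\int z\,\wick{\cos\phi}$ has Gaussian
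tails, see Appendix~\ref{a:mom}, and we set $\avg F_z=\E[Fe^V]/\E[e^V]$.
Expanding the exponential gives $\E[e^V]=Z[z,z]$, where in planar coordinates
\[
Z[z_+,z_-]=\sum_{n\ge0}\frac1{n!^2}\int\frac{|\Delta(x)|^{2g}|\Delta(y)|^{2g}}{\prod_{i,j}|x_i-y_j|^{2g}}
\prod_{i=1}^nz_+(x_i)z_-(y_i)\,dx\,dy
\]
is the partition function of the neutral Coulomb gas. For bounded real $f$ with
$\nabla f\in L^2$, put $\Phi(f)=\beta^{-1}(\nabla f,\nabla\phi)$. The same expansion gives
\begin{equation}\label{e:SGT}
\avg{e^{i\Phi(f)}}_z=e^{-\|\nabla f\|_2^2/2\beta}\,\frac{Z[ze^{-f},ze^{f}]}{Z[z,z]} .
\end{equation}

In the next lemma, $h$ and $h_j$ are real test distributions of finite energy.
\emph{Cutting} means replacing the free field by independent Neumann fields on the pieces
of a partition of the domain.

\begin{lemma}\label{l:cor}
(i) If $\int h\in\Z$, then $\avg{\cos\phi(h)}_z$ increases with $z$ and is positive for $z\not\equiv0$.
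If $\int h=0$, then $\avg{e^{\phi(h)}}_z$ decreases with $z$. If $\int h_j=1$ and
$\Xi(\theta)=\avg{\exp\sum_j(\cos(\phi(h_j)-\theta)-1)}_z$, then $\Xi(\theta)/\Xi(0)$ decreases with $z$.

\noindent(ii) Cutting changes these quantities in the same direction as decreasing $z$.

\noindent(iii) If $\int h=0$ and $v=\avg{\phi(h)^2}_z$, then
$\avg{\cos\phi(h)}_z\ge e^{-v/2}$ and $\avg{e^{\phi(h)}}_z\ge e^{v/2}$.
\end{lemma}

\begin{proof}
These are the inequalities of \cite{Gin,FP,MMP,RS}, and we recall their common proof.
Regularize, and add a small mass. For independent copies $\phi,\phi'$, put
$\chi=(\phi+\phi')/2$ and $\eta=(\phi'-\phi)/2$. Under the Gaussian measure these are independent
and identically distributed, and
\[
\cos\phi+\cos(\phi'-\theta)=2\cos(\chi-\tfrac\theta2)\cos(\eta-\tfrac\theta2).
\]
Expanding the exponential shows that the interacting expectation of $F(\chi)F'(\eta)$ is a
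positive semidefinite form in $(F,F')$. Now $\cos\phi-\cos\phi'=2\sin\chi\sin\eta$ and
$\cosh\phi-\cosh\phi'=-2\sinh\chi\sinh\eta$. These identities give the signs of the derivatives in (i)
with respect to the coefficient of any cosine. Item (ii) follows since cutting decreases the
quadratic form and $-x^2/2=\lim_{\epsilon\to0}\epsilon^{-2}(\cos\epsilon x-1)$.
The Cauchy--Schwarz inequality for the form gives $\avg{\cos2\phi(h)}\ge\avg{\cos\phi(h)}^4$,
and likewise for $\cosh$. Iterating this gives (iii).
\end{proof}

\section{Screening at a polynomial rate}\label{s:scr}

In this section, we prove that the field is nearly constant wherever the activity is large.

\begin{proposition}\label{p:scr}
Let $E$ be a real square integrable vector field. Let $D_j$ be finitely many disjoint rectangles
with sides in $[r_j,10r_j]$, on which $z\ge\zeta_j$, $|E|\le A_j/r_j$, and $|\nabla E|\le A_j/r_j^2$. Then
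\begin{equation}\label{e:scr}
\log\avg{e^{(E,\nabla\phi)}}_z\le\frac\beta2\int_{(\bigcup D_j)^c}|E|^2
+C\sum_jA_j^2\Big(\frac{(1+A_j)^2}{\zeta_jr_j^{2-g}}\Big)^{\delta},
\end{equation}
where $\delta\in(0,\frac12]$. Moreover, if $Y$ is the average of $\phi$ over a square of side $r$
on which $z\ge\zeta$, then $\avg{\cos Y}_z\to1$ uniformly as $\zeta r^{2-g}\to\infty$.
\end{proposition}

By Lemma~\ref{l:cor}(iii), the right-hand side of \eqref{e:scr} also bounds half the variance of $(E,\nabla\phi)$.

\subsection{The Neumann square}

Let $\avg\cdot_L$ refer to the Neumann unit square with activity $L^{2-g}$. Cutting
$\avg\cdot_{kL}$ into $k^2$ squares gives independent rescaled copies of $\avg\cdot_L$.
Let $X=\int\partial_1\phi$ be the difference of the averages over the right and left sides,
and let $Y=\int\phi$. Put $\Lambda_L(s)=\log\avg{e^{sX}}_L$ and $\lambda(L)=\Lambda_L(1)\le\beta/2$.

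By symmetry, $\Lambda_L(s)\le Cs^2\lambda(L)$ for $|s|\le1$. Let $E_k$ be the average of $E$ over
the squares of mesh $1/k$. Cut into these squares and apply H\"older's inequality on each.
For $|E|\le k/3$ and $L'\ge kL$ this gives
\begin{equation}\label{e:cut}
\log\avg{e^{(E,\nabla\phi)}}_{L'}\le C\lambda(L)\|E\|_2^2+C\|E-E_k\|_2^2 .
\end{equation}

\begin{lemma}\label{l:square}
One has $\lambda(L)\le CL^{-\delta}$, and $\avg{\cos Y}_L\to1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
\step{Decay without a rate}
As $L\to\infty$, $\Lambda_L$ decreases to the log-Laplace transform $\Lambda$ of a limit law,
with some variance $v$. Cutting gives $\Lambda(s)\le k^2\Lambda(s/k)\to vs^2/2$, and
Lemma~\ref{l:cor}(iii) gives the reverse inequality. So the limit is Gaussian.
On the other hand, $kX$ is a signed sum of the side averages of $2k$ different small squares.
Cutting gives $\avg{\cos kX}_{kL}\ge c^{2k}$ for $L\ge1$ and $k\ge2$.
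Hence $e^{-vk^2/2}\ge c^{2k}$ for all $k\ge2$. Thus $v=0$ and $\lambda(L)\to0$.

\step{Pinning}
Suppose that $L\ge1$ and $\lambda(L)\le\epsilon$, with $\epsilon$ small. Put
$n=\lceil\epsilon^{-0.3}\rceil$, $m=\lceil\epsilon^{-0.45}\rceil$, and $k=nm\lceil1/\epsilon\rceil$.
Work under $\avg\cdot_{kL}$, and let $Y_B$ be the averages over the $n^2$ blocks $B$ of side $1/n$.
Compare $Y_B$ with the average over its row, and the latter with $Y$. This writes
$Y_B-Y=(E,\nabla\phi)$, where $|E|\le2n$, $\|E\|_2^2\le Cn$, and $|\nabla E|\le Cn^2$ on each block.
By \eqref{e:cut}, $\avg{e^{\pm(Y_B-Y)/\sqrt{n\epsilon}}}\le C$. Therefore the event
$\Omega=\{\max_B|Y_B-Y|\le1/n\}$ has probability at least $1-Cn^2\exp(-c\epsilon^{-0.05})$.

Let $\Xi(\theta)=\avg{\exp\sum_B(\cos(Y_B-\theta)-1)}$. For a single Neumann block, the Fourier
coefficients of the corresponding function of $\theta$ are nonnegative, and the first is bounded
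below. Since $\Xi(0)\le1$, Lemma~\ref{l:cor} gives $\Xi(\theta)\le e^{-cn^2(1-\cos\theta)}$. Thus
\[
\int_{-\pi}^\pi(1-\cos\theta)\,\Xi(\theta)\,d\theta\le Cn^{-3}.
\]
Restricting to $\Omega$ and to $|\theta-Y|\le1/n$ bounds the same integral below by
$cn^{-1}\avg{(1-\cos Y)\1_\Omega}$. Hence
\begin{equation}\label{e:pin}
1-\avg{\cos Y}_{kL}\le Cn^{-2}.
\end{equation}
By monotonicity in $L$, this proves the second claim.

\step{Gain}
Now work under $\avg\cdot_{mkL}$, with blocks of side $1/m$. Let $X'$ be the average over the
last column of blocks minus the average over the first. By \eqref{e:cut},
\[
\avg{e^{\pm X/\sqrt\epsilon}}+\avg{e^{\pm X'/\sqrt\epsilon}}\le C,\qquad \avg{(X-X')^2}\le C\epsilon/m .
\]
The variable $mX'$ is a signed sum of $2m$ block averages. Cutting and \eqref{e:pin} give
$1-\avg{\cos mX'}\le Cm/n^2$. The event $|X'|>1/m$ has probability at most
$C\exp(-c\epsilon^{-0.05})$, so $\avg{X'^2}\le C/(mn^2)\le C\epsilon^{1.05}$.
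The same bound follows for $\avg{X^2}$, and then for $\lambda(mkL)$. For small $\epsilon$ we have shown
\[
\lambda(L)\le\epsilon\quad\Longrightarrow\quad\lambda(\epsilon^{-3}L)\le\epsilon^{1.04}.
\]
Along the iteration $L\epsilon^{75}$ is constant, so $\lambda(L)\le CL^{-1/78}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:scr}}

Set the activity to zero outside the $D_j$ and cut them out. The complement contributes at most
the first term of \eqref{e:scr}. Rescale a given rectangle to $r=1$, and put $\Theta=\zeta/(1+A)^2$.
If $\Theta\le1$, the Gaussian bound $CA^2$ suffices. Otherwise cut the rectangle into squares of
side $1/k$, where $k=\lceil3(1+A)\Theta^{1/4}\rceil$, and a remainder of area $O(1/k)$. After rescaling,
each square has activity at least $c\Theta^{1/2}$. As in \eqref{e:cut}, and by
Lemma~\ref{l:square}, the rectangle contributes at most $CA^2(\Theta^{-\delta}+k^{-1})$.
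The last claim of the proposition follows by cutting out the square. \qed

\section{Negative correlation of like charges}\label{s:rep}

Let $N^\pm(f)$ be the sum of $f$ over the positive, respectively negative, charges of the
Coulomb gas, and let $q(f)=N^+(f)-N^-(f)$. In this section, activities have compact support.

\begin{proposition}\label{p:rep}
For any activities $z_\pm$, any bounded piecewise continuous $f,f'\ge0$ with $ff'=0$, and any signs
$\sigma,\sigma'$, one has $\sigma\sigma'\cov(N^\sigma(f),N^{\sigma'}(f'))\le0$.
\end{proposition}

We use this in the following form. Let $\cov_f$ refer to the gas with activities
$z_\pm=ze^{\mp f}$, and put $\avg F^f=\avg{Fe^{i\Phi(f)}}_z/\avg{e^{i\Phi(f)}}_z$.

\begin{corollary}\label{c:infl}
Let $u,v\ge0$ be Lipschitz with compactly supported gradients and $uv=0$. If $f_1$ vanishes
outside $\{u=1\}$ and $f_2$ vanishes outside $\{v=1\}$, then
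\[
\sum_{\sigma,\sigma'}|\cov_f(N^\sigma(f_1),N^{\sigma'}(f_2))|
\le\|f_1\|_\infty\|f_2\|_\infty\,\big|\avg{\Phi(u)\Phi(v)}^f-\avg{\Phi(u)}^f\avg{\Phi(v)}^f\big| .
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{p:rep}, the left-hand side is at most
$-\|f_1\|_\infty\|f_2\|_\infty\cov_f(q(u),q(v))$. Differentiate the logarithm of \eqref{e:SGT} in the
directions $u$ and $v$, and use $(\nabla u,\nabla v)=0$.
\end{proof}

\subsection{A stable polynomial}

A polynomial is \emph{stable} if it does not vanish when all variables lie in the open upper
half-plane. We use the following facts from \cite{BBL}, with the zero polynomial allowed.
The polynomial $\det(\sum_i\zeta_iM_i)$ is stable if the $M_i$ are positive semidefinite.
Stability is preserved by limits, by positive rescalings and real specializations of variables,
and by extracting the coefficient of a power of a variable.
If a random set has a stable generating polynomial, then the indicators of any two points are
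negatively correlated.

\begin{lemma}\label{l:stable}
Let $x_1,\dots,x_N\in\C$ be distinct and let $A_0\subset\{1,\dots,N\}$. For $A$ with $|A|=|A_0|$,
put $q_i=\1_A(i)-\1_{A_0}(i)$. Then the following polynomial is stable:
\[
\sum_{|A|=|A_0|}\ \prod_{i\in A}\zeta_i\prod_{i<j}|x_i-x_j|^{2gq_iq_j}.
\]
\end{lemma}

\begin{proof}
For $g=1$ the polynomial is a determinant. We lower $g$ by filling the plane with small conductors.
Throughout we ignore positive constants and positive factors of the form $\prod_{i\in A}c_i$,
which do not affect stability. Let $\cE(\mu,\mu')=-\iint\log|x-y|\,\mu(dx)\mu'(dy)$ and
$\cE(\mu)=\cE(\mu,\mu)$. Let $\rho$ be the neutral measure that spreads $q_i$ uniformly over the
circle of small radius $s$ about $x_i$.

\step{Conductors}
Take $K$ disjoint closed disks that avoid the disks $B(x_i,2s)$. Let $O_k$ be their boundary circles
and $o_k$ their centers. Fix $M$, and let $\mathbf v(x)=(1,x,x^2,\dots)$ have $|A_0|+KM$ entries.
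Let $\mu_k$ be arclength on $O_k$ multiplied by
$\prod_{k'\ne k}|y-o_{k'}|^{-2M}\prod_{i\in A_0}|y-x_i|^{-2}$. In the stable polynomial
\[
\det\Big(\sum_i\zeta_i\mathbf v(x_i)\mathbf v(x_i)^*+\sum_k\xi_k\int\mathbf v\mathbf v^*\,d\mu_k\Big)
\]
extract the coefficient of $\prod_k\xi_k^M$. By the Cauchy--Binet formula, the result has coefficients
\begin{equation}\label{e:CUE}
e^{-\cE(\rho)}\,\mathbf E\big[e^{-2\cE(\nu,\rho)-\mathcal Q(\nu)}\big],\qquad
\nu=\sum_k\nu_k,\quad \mathcal Q(\nu)=\sum_{k\ne k'}\cE(\nu_k,\nu_{k'}).
\end{equation}
Here the $\nu_k$ are the centered counting measures of independent circular unitary ensembles
with $M$ points on $O_k$.

By the strong Szeg\H o theorem \cite[Chapter~6]{Sim}, the Laplace transform of $\nu_k$ at a smooth
real function increases with $M$ to that of the Gaussian law with formal density $e^{-\cE(\nu_k)}$.
The form $\mathcal Q$ has an analytic kernel, so it is trace class relative to $\sum_k\cE(\nu_k)$.
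Its spectrum lies strictly above $-1$, because $\cE$ is positive definite on neutral charges.
The exponential of the negative part of $\mathcal Q$ is a Gaussian average of real exponentials.
The bound on Laplace transforms therefore shows that the integrand in \eqref{e:CUE} is bounded in
$L^{1+\epsilon}$ for some $\epsilon>0$. As $M\to\infty$, we thus obtain a stable polynomial with coefficients
$e^{-\cE'(\rho)}$, where
\[
\cE'(\rho)=\min_\nu\cE(\rho+\nu)
=\sup\Big\{2\int w\,d\rho-\frac1{2\pi}\int|\nabla w|^2:\ w\text{ is constant on each disk}\Big\}.
\]
The minimum is over charges on the circles that are neutral on each circle.

\step{Homogenization}
Let $D=B(0,R_0)\setminus\bigcup_i\overline{B(x_i,2s)}$ and $r\in(0,\frac12)$. Use all disks in $D$ of radius
$r\eta$ with centers in $\eta\Z^2$. By periodic homogenization with perfectly conducting inclusions
\cite[Chapter~3]{JKO}, as $\eta\to0$ the supremum converges to the unconstrained supremum with
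$|\nabla w|^2$ multiplied by a constant $\varepsilon(r)$ on $D$. This constant is the value of the
cell problem, and it is a scalar by symmetry. It is continuous in $r$, tends to $1$ as $r\to0$,
and tends to $\infty$ as $r\to\frac12$ \cite{Kel}. Choose $r$ with $\varepsilon(r)=1/g$.
As $R_0\to\infty$ and $s\to0$, the energy becomes
\[
-2g\sum_{i<j}q_iq_j\log|x_i-x_j|+c(s)\sum_iq_i^2+o(1).
\]
Since $q_i^2$ is affine in $\1_A(i)$, the middle term can be ignored.
\end{proof}

\subsection{Proof of Proposition~\ref{p:rep}}

Restrict the positive and negative charges to two interlaced fine lattices, and let $A_0$ be the set
of negative sites. Lemma~\ref{l:stable} gives $\cov(q_i,q_j)\le0$ for $i\ne j$, for all activities.
This is the lattice version of the claim.

Now let the mesh tend to zero. The terms $Z_n$ of the partition function converge, because
Cauchy's determinant identity bounds the integrand by $C_n\sum_\pi\prod_i|x_i-y_{\pi(i)}|^{-2g}$.
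The series converge uniformly, because $\sum_nZ_ns^n$ has only negative zeros by
Lemma~\ref{l:stable}, so that $Z_n\le Z_1^n/n!$. Hence the covariances converge. \qed

\section{Construction and factorization of the cone amplitudes}\label{s:cone}

The \emph{spindle} with slopes $\kappa_1,\kappa_2$ and height $d\ge1$ is the cylinder with activity
\[
z=e^\ell,\qquad \ell(t)=\min\{\kappa_1t,\kappa_2(T-t)\},\qquad T=\frac d{\kappa_1}+\frac d{\kappa_2}.
\]
The activity is maximal at $t_*=d/\kappa_1$. Let $\cV'_a(s)$ be the insertion \eqref{e:V} with
$\bar\phi(T+S)$ in place of $\bar\phi(-S)$. Write $\cV_a=\cV_a(t_*)$ and $\cV_a'=\cV'_a(t_*)$.
We also need a half charge at the point $w_*=(t_*-1,0)$. With $r_d=e^{-d/(2-g)}$, let
\[
H=\lim_{\epsilon\to0}H_\epsilon,\qquad
H_\epsilon=\epsilon^{-g/4}e^{i(\phi_{\epsilon r_d}(w_*)-\bar\phi(t_*))/2}.
\]

\begin{proposition}\label{p:fact}
(i) The limit $G_\kappa$ exists and is analytic and even in $|\re a|<\frac12+\omega$. It is positive
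for real $a$, and $\inf_{y\in\R}G_\kappa(iy)>0$. On closed substrips,
$\log|G_\kappa(a)|\le C_\kappa(1+|a|)^3$. For $\kappa\le1$ and $|\re a|\le\frac12$, one can take $C_\kappa=C/\kappa$.

\noindent(ii) On the spindle,
$\avg{\cV_{a_1}\cV'_{a_2}}\to G_{\kappa_1}(a_1)G_{\kappa_2}(a_2)$ as $d\to\infty$, for all $a_j$ in the
respective strips. Fix $\tau_0>0$. If $\kappa_1=\kappa_2=1/\tau$ with $\tau\ge\tau_0$, and
$a_j\in[-\frac12,\frac12]$, then the error is at most $e^{C\tau-\delta d}$, with $C,\delta$ independent of $\tau$.
This remains true if the activity is set to zero where $\ell<-d$.

\noindent(iii) For real $a_1,a_2$ in the strips and $j\in\{0,1\}$, as $d\to\infty$,
\[
\frac{\avg{\cV_{a_1}\cV'_{a_2}He^{ij\bar\phi(t_*)}}}{\avg H}\to G_{\kappa_1}(a_1)G_{\kappa_2}(a_2).
\]
\end{proposition}

\subsection{The neighborhood of a tip}

\begin{lemma}\label{l:tip}
Let $t_0\in\R$ and $a\in\C$, and put
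\[
u(t)=\1_{t<t_0}\,e^{g(2|\re a|-1)_+(t_0-t)}\sup_\theta z(t,\theta),\qquad u_j=\sup_{[j,j+1]}u .
\]
Assume that $u\le1$ and $U=\sum_{j\in\Z}u_j<\infty$. There are functions $N_a$ of the field on the ring
$t_0$, analytic in $a$, such that for all $F$ depending only on $\{t\ge t_0\}$,
\[
\avg{\cV_a(t_0)F}_z=e^{-ga^2t_0}\avg{FN_a/N_0}_z .
\]
Here $N_0$ is the conditional partition function of $\{t<t_0\}$. Uniformly in the field,
$|N_a-1|\le e^{CU}-1$, and $N_a\ge e^{-CU}$ if $\re a=0$.
Using a finite $S$ in \eqref{e:V}, or setting $z=0$ on $\{t<-S\}$, changes $N_a$ by at most
$Ce^{CU}\sum_{j\le-S}u_j$.
\end{lemma}

The lemma applies when $z\le e^{\kappa t}$, $t_0\le0$, and $|\re a|<\frac12+\omega$, and then $u$ decays exponentially.

\begin{proof}
Given the field on $\{t\ge t_0\}$, the free field below is a Dirichlet field plus a harmonic
function. Expand $e^V$ into charges $\sigma_i$ at heights $t_i$, and let $Q(t)=\sum_{t_i<t}\sigma_i$.
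The harmonic function contributes phases, and $\phi^\perp$ contributes a positive factor.
Apart from $e^{-ga^2t_0}$, the ring averages contribute
\[
\exp\Big(-g\int_{-\infty}^{t_0}(Q^2+2aQ\1_{t>-S})\,dt\Big).
\]
Since $Q$ is an integer, $Q^2-2|\re a||Q|\ge-(2|\re a|-1)_+|Q|$. Also
$\int^{t_0}|Q|\le\sum_i(t_0-t_i)$. So the series is dominated term by term by that of
$\E\exp(2\int u\,\wick{\cos\phi^\perp})$, which is at most $e^{CU}$ by Lemma~\ref{l:mom}.

The modifications in the last claim only affect terms with a charge below $-S$. Let
$U'=\sum_{j\le-S}u_j$, which we may assume is at most $1$. These terms sum to at most $U'$ times the majorant
in which $u$ is replaced by $u/U'$ below $-S$.

For imaginary $a$, the insertion is a real Cameron--Martin shift. Jensen's inequality then gives the lower bound.
\end{proof}

Cutting the cylinder into rings of width about one, Proposition~\ref{p:scr} gives the following.
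If $z\ge e^{\kappa t}$ on $[s,s']$, with $0\le s\le s'-1$, then for all real $y$,
\begin{equation}\label{e:ring}
\log\avg{e^{y(\bar\phi(s')-\bar\phi(s))}}_z\le C(1+\kappa^{-1})(1+|y|)^3e^{-\delta\kappa s}.
\end{equation}

\subsection{Proof of Proposition~\ref{p:fact}}

First let $a_1,a_2$ be real. We call an error \emph{small} if it decays exponentially in $d$.
In the uniform setting of (ii), all constants below are $e^{O(\tau)}$, and all rates are
independent of $\tau$. We may assume that $d$ is large, since otherwise Lemma~\ref{l:tip} gives the bound.

\step{Step 1: reductions}
Set the activity to zero where $\ell<-d$. By Lemma~\ref{l:tip} with $t_0=0$, and its mirror image,
the error is small. Next move the compensating rings from $t_*$ to $s_1=d/(3\kappa_1)$ and
$s_2=T-d/(3\kappa_2)$. By Lemma~\ref{l:tip} and \eqref{e:ring}, this error is small too.
With $S_j=d/\kappa_j$, we can now write
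\[
\cV_{a_1}(s_1)=e^{ga_1^2S_1}e^{i\Phi(f_1)},\qquad f_1(t)=2ga_1(s_1-\max\{t,-S_1\})_+,
\]
and similarly $\cV'_{a_2}(s_2)=e^{ga_2^2S_2}e^{i\Phi(f_2)}$.

Let $f=\lambda f_1+\lambda'f_2$ with $\lambda,\lambda'\in[0,1]$, and put
$m=g\lambda^2a_1^2S_1+g\lambda'^2a_2^2S_2$. Proposition~\ref{p:scr} gives
$\frac12\avg{\Phi(f)^2}\le m+C$, so $\avg{e^{i\Phi(f)}}\ge ce^{-m}$ by Lemma~\ref{l:cor}(iii).
Together with Lemma~\ref{l:tip}, this gives
\begin{equation}\label{e:twist}
|\avg F^f|\le C\avg{|F|}\qquad\text{if $F$ depends only on }\{0\le t\le T\}.
\end{equation}

\step{Step 2: decoupling the insertions}
Let $u$ fall linearly from $1$ to $0$ on $[s_1,s_1+1]$, and let $v$ rise linearly from $0$ to $1$ on
$[s_1+1,s_1+2]$. Both are constant elsewhere. By \eqref{e:ring}, $\Phi(u)$ and $\Phi(v)$ have small
variance. By \eqref{e:SGT},
\[
\partial_\lambda\partial_{\lambda'}\log\avg{e^{i\Phi(f)}}=\cov_f(q(f_1),q(f_2)).
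\]
This is small by Corollary~\ref{c:infl} and \eqref{e:twist}, since $\|f_j\|_\infty=O(d)$.
So $\avg{\cV_{a_1}(s_1)\cV'_{a_2}(s_2)}$ factorizes up to a small error.

\step{Step 3: removing the distant activity}
Multiply the activity on $B=\{t>s_1+2\}$ by $\mu\in[0,1]$. The bounds above persist for $f=\lambda f_1$, and
\[
\mu\partial_\mu\partial_\lambda\log\avg{e^{i\lambda\Phi(f_1)}}
=-\cov_{\lambda f_1}\big(q(f_1),N^+(\1_B)+N^-(\1_B)\big)
\]
is small for the same reason. Integrate over $\mu\in[e^{-2d},1]$, which costs a factor $2d$.
At $\mu=e^{-2d}$, the conditional partition function of $B$ is $1+O(e^{-d})$ by Lemma~\ref{l:tip}.
Thus, up to a small error, $\avg{\cV_{a_1}(s_1)}$ equals its value for the activity
$e^{\kappa_1t}\1_{[-S_1,s_1+2]}$.

\step{Step 4: items (i) and (ii)}
Steps 1 and 3 also apply to $G^{(d')}_{\kappa_1}(a_1)$ for $d'\in[d/2,d]$, and they lead to the same value.
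Summing over dyadic $d$, we see that $G_\kappa^{(d)}(a)$ converges exponentially fast for real $a$,
and (ii) follows for real charges. The limit is positive by the lower bound in Step~1.
For complex $a$,
\[
G^{(d)}_\kappa(a)=\avg{e^{ia(\bar\phi(0)-\bar\phi(d/\kappa))}N_a/N_0}.
\]
Lemma~\ref{l:tip} and \eqref{e:ring} give the upper bounds in (i), uniformly in $d$, and likewise on
the spindle. Vitali's theorem extends the convergence to complex charges. For $a=iy$, we have
$N_a/N_0\ge c$, and Jensen's inequality gives $G_\kappa(iy)\ge c$. Evenness follows from $\phi\mapsto-\phi$.

\step{Step 5: item (iii)}
In logarithmic coordinates on the disk $B(w_*,r_d)$, the activity is at most $e^{(2-g)t}$.
By Lemma~\ref{l:tip}, replacing $H$ by $H_\epsilon$ costs $o(1)$ as $\epsilon\to0$, uniformly in $d$.

Write $H_\epsilon=\epsilon^{-g/4}e^{i\Phi(f_*)}$, where $f_*$ is the potential of the two charges.
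Apply Proposition~\ref{p:scr} with Whitney squares around $w_*$, from scale $r_d$ up to scale one.
A square of side $r$ contributes $O((r_d/r)^\delta)$, and there are boundedly many per dyadic scale.
Hence $\frac12\avg{\Phi(f_*)^2}\le\frac g4\log\frac1\epsilon+C$. So $\avg{H_\epsilon}\ge c$, uniformly in $\epsilon$ and $d$.

Now fix $\epsilon$. We have $\|f_*\|_\infty=O(d)$, and $\nabla f_*$ decays exponentially in $|t-t_*|$.
At the cost of a small error, make $f_*$ constant on each side of $[s_1+2,s_2-2]$. Then \eqref{e:twist}
still holds when $\lambda'f_*$ is added to $f$, with a constant depending on $\epsilon$.
Step~2 separates $f_1$ from $f_2+f_*$, and its mirror image separates $f_2$ from $f_*$.
Finally, $e^{i\bar\phi(t_*)}\to1$ in $L^2$ by the two claims of Proposition~\ref{p:scr}.
Let $d\to\infty$ and then $\epsilon\to0$. \qed

\section{The reflection relation -- proof of Theorem~\ref{t:refl}}\label{s:refl}

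\subsection{Duality of Coulomb integrals}

Let $\mu_n(dy)=(\pi^nn!)^{-1}|\Delta(y)|^2\,dy$ on $\C^n$. We use the following identity from
\cite{BaF}; see also \cite[(6.1)]{DM}. A proof is included in Appendix~\ref{a:DA}.
Let $t_1,\dots,t_{n+k+1}\in\C$ be distinct. Let the weights $b_1,\dots,b_{n+k+1},b_\infty\in(0,1)$ have sum $n+1$. Then
\begin{equation}\label{e:DA}
\int\prod_{i,j}|y_i-t_j|^{-2b_j}\mu_n(dy)
=\frac{\prod_{i<j}|t_i-t_j|^{2-2b_i-2b_j}}{\GC(b_\infty)\prod_j\GC(b_j)}
\int\prod_{i,j}|v_i-t_j|^{2b_j-2}\mu_k(dv).
\end{equation}
The integral over $n$ negative charges in the presence of $m$ half charges $x_i\ne0$ is
\[
I^m_n(p;x)=\prod_{i=1}^m|x_i|^{gp}\int|\Delta(y)|^{2g-2}\prod_{j=1}^n|y_j|^{-2+g-2gp}\prod_{i,j}|x_i-y_j|^{-g}\,\mu_n(dy).
\]

\begin{lemma}\label{l:dual}
Let $0<p<\frac12$ and $c(p)=\GC(gp)\GC(\gamma-gp)/\GC(\gamma)$. If no three $x_i$ coincide, then
\[
I^{2k}_k(p)=I^{2k}_k(-p),\qquad I^{2k+1}_{k+1}(p)=c(p)\,I^{2k+1}_k(-p).
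\]
\end{lemma}

\begin{proof}
Suppose that $j$ variables in $I^m_n(p)$ tend together to $0$ or to $\infty$. The scaling exponent is
$gj(j-2p)$ in the first case and $gj(2n-m-2p-j)$ in the second. So the integrals in the lemma
converge. They are analytic in $0<\re g<1$, and continuous in $x$ as long as no three points coincide.
We may therefore assume that the $x_i$ are distinct and that $g>0$ is small. Then all weights below
lie in $(0,1)$, and all integrands are positive.

Let $1\le n\le m$. In $I^m_n(p)$, substitute the following case of \eqref{e:DA}:
\[
|\Delta(y)|^{2g-2}=\frac{\GC(n\gamma)}{\GC(\gamma)^n}\int\prod_{i,j}|u_i-y_j|^{g-2}\mu_{n-1}(du).
\]
Then apply \eqref{e:DA} to the $y$-integral. The weights are $1-\gamma$ at each $u_i$, $\gamma$ at each $x_i$,
$1-\gamma+gp$ at $0$, and $1-\gamma(m-n+2p)$ at $\infty$.

In $I^m_{m-n}(-p)$, substitute instead
\[
|\Delta(y)|^{2g-2}\prod_j|y_j|^{-2+g+2gp}
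=\frac{\GC(\gamma(m-n+2p))}{\GC(\gamma)^{m-n}\GC(gp)}
\int\prod_i|u_i|^{2gp-2}\prod_{i,j}|u_i-y_j|^{g-2}\mu_{m-n}(du).
\]
Apply \eqref{e:DA} to the $y$-integral again. The weights are now $1-\gamma$ at each $u_i$, $\gamma$ at each $x_i$,
and $1-n\gamma$ at $\infty$.

In both cases the interaction between $u$ and $x$ cancels, and we obtain
\[
I^m_n(p)=\frac{\GC(\gamma-gp)}{\GC(\gamma)}\,\mathcal K I^{m-1}_{n-1}(p-\tfrac12),\qquad
I^m_{m-n}(-p)=\frac1{\GC(gp)}\,\mathcal K I^{m-1}_{m-n}(\tfrac12-p),
\]
with the same operator
\begin{multline*}
\mathcal KF(x)=\frac{\GC(n\gamma)\GC(\gamma(m-n+2p))}{\GC(\gamma)^m}\,|\Delta(x)|^{2-2g}\prod_i|x_i|^{-gp}\\
\times\int\prod_j|v_j|^{g(p-1/2)}\prod_{i,j}|x_i-v_j|^{g-2}F(v)\,\mu_{m-1}(dv).
\end{multline*}
Since $I^0_0=1$ and $c(\frac12-p)=c(p)$, both identities follow by induction on $m$.
\end{proof}

\subsection{An exact identity on the spindle}

\begin{lemma}\label{l:exact}
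Let $0<p<\frac12$ and $\omega_j=\kappa_j/2g$. On the spindle, for all large $d$,
\[
\avg{\cV_{\omega_1+p}\,\cV'_{\omega_2+\frac12-p}\,He^{i\bar\phi(t_*)}}
=\pi c(p)\,\avg{\cV_{\omega_1-p}\,\cV'_{\omega_2-\frac12+p}\,H}.
\]
\end{lemma}

\begin{proof}
Both expectations have the form $\avg{\cV_{\omega_1+p_0}\cV'_{\omega_2-p_\infty}He^{ij\bar\phi(t_*)}}$,
where $p_\infty=p_0+\frac12-j$. The two cases are $(j,p_0)=(1,p)$ and $(j,p_0)=(0,-p)$.
Expand $e^V$. By the majorants in the proof of Lemma~\ref{l:tip}, the limits defining the insertions
can be taken term by term. Only terms with $k$ positive and $k+j$ negative charges contribute.

Let $Q(t)$ be the total charge of the particles below $t$, including the half charge. The ring
$t_*$ carries the charge $-\omega_1-\omega_2$. So the ring averages contribute
\[
\lim_{S\to\infty}\exp\Big(gS(\omega_1+p_0)^2+gS(\omega_2-p_\infty)^2
-g\int_{-S}^{T+S}\Big(p_0+Q+\frac{\ell'}{2g}\Big)^2dt\Big).
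\]
Expand the square and integrate by parts. Multiply by the contribution of $\phi^\perp$, and write
$x_i=e^{t_i+i\theta_i}$ for the position of the charge $\sigma_i\in\{1,-1,\frac12\}$. The result is
\begin{equation}\label{e:weight}
r_d^{g/4}\exp\Big(-\frac1{4g}\int_0^T\ell'^2\,dt-gp_\infty^2T\Big)
\prod_ie^{\sigma_i\ell(t_i)}|x_i|^{g\sigma_i^2+2gp_0\sigma_i}\prod_{i<i'}|x_i-x_{i'}|^{2g\sigma_i\sigma_{i'}} .
\end{equation}
Each unit charge is integrated against $e^{\ell(t_i)}|x_i|^{-2}dx_i$. So $\ell$ drops out for the
negative charges. Regard each positive charge as two coinciding half charges. Then the integral over the
negative charges, together with all powers $|x_i|^{2gp_0\sigma_i}$, equals $\pi^{k+j}I^{2k+1}_{k+j}(p_0)$.
The other factors are the same in both cases, since $p_\infty^2=(\frac12-p)^2$.
Apply Lemma~\ref{l:dual}.
\end{proof}

\subsection{Solving the shift equation}

Let $R_\kappa(p)=G_\kappa(\omega+p)/G_\kappa(\omega-p)$, which is meromorphic in $|\re p|<\frac12$.
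Divide the identity of Lemma~\ref{l:exact} by $\avg H$, and let $d\to\infty$.
Proposition~\ref{p:fact}(iii) gives
\[
R_{\kappa_1}(p)R_{\kappa_2}(\tfrac12-p)=\pi c(p)\qquad(0<p<\tfrac12).
\]
The slopes are arbitrary, so $R_\kappa$ does not depend on $\kappa$. The function $R$ satisfies
the same equation, because $R(p)=(\pi\GC(1-\gamma)/\gamma^2)^{2p}\,\gamma\,\GC(gp)/\GC(2p)$.
It has no zeros or poles in the strip. The ratio $r=R_\kappa/R$ satisfies
\[
r(p)r(\tfrac12-p)=1,\qquad r(p)r(-p)=1 .
\]
Hence it extends to a meromorphic function on $\C$ with period $\frac12$.

Given $p$ with $0<\re p<\frac12$, choose the cone with $\omega=\re p$. Then $\omega-p$ is imaginary,
so $G_\kappa(\omega-p)>0$. Thus $r$ has no poles in $0<\re p<\frac12$, and by the first relation it has
no zeros there. On the imaginary axis $|r|=1$. So $\log r$ is entire, odd, and periodic.

To bound it, take $\omega=0.1$ and a disk of radius $0.3$ centered at $\omega+iy$. Put $M=C(1+|y|)^3$.
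On the disk, $\log|G_\kappa(\omega\pm p)|\le M$ and $|\log|R||\le M$. The subharmonic function
$\log|G_\kappa(\omega-p)|$ is at least $-C$ at the center. Its negative part therefore has integral $O(M)$ over the
disk, and so does $\log^+|r|$. By the mean value inequality, $\log|r|\le CM$ on the concentric
disk of radius $\frac14$, which spans a period.

An entire function whose real part has a polynomial upper bound is a polynomial. Since $\log r$ is
periodic and odd, it vanishes. \qed

\section{Thin cones}\label{s:thin}

From now on $\kappa=1/\tau$, so that $\omega=1/(2g\tau)$. Formula \eqref{e:cone} shows that
$G^*_{1/\tau}(a)$ is analytic in $\re\tau>0$ when $|\re a|\le\frac14$. For such $a$,
\begin{equation}\label{e:Gstar}
|\log G^*_{1/\tau}(a)|\le C|\tau|(1+|a|)^4\qquad(|\arg\tau|\le\tfrac\pi4,\ |\tau|\ge\tfrac12\tau_0).
\end{equation}

\begin{proposition}\label{p:thin}
For every $K\ge1$ and all sufficiently large $\tau$,
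$|\log(G_{1/\tau}(a)/G^*_{1/\tau}(a))|\le e^{-\tau^K}$ for all $a\in[-\frac14,\frac14]$.
\end{proposition}

A nontrivial periodic factor would give the law of the field at the tip, after an exponential tilt,
a structure on the large scale $\tau$. We exclude this by showing that the law is essentially unimodal.

\subsection{Total positivity and unimodality}

Let $Z(\xi,\xi')$ be the partition function on a finite cylinder, with any activity and with constant
boundary values $\xi,\xi'$. It includes the Gaussian factor. For $y\in\R$, give
$(\xi,\xi')\in\R\times[0,2\pi)$ the density proportional to
$k(\xi,\xi')=e^{-y(\xi-\xi')}Z(\xi,\xi')$. Let $\psi$ be the characteristic function of $\xi-\xi'$.

\begin{lemma}\label{l:uni}
There is an absolute constant $\eta>0$ such that, if $0<x_0\le\eta$ and $|\psi(x_0)|\ge1-\eta$, then
$|\psi(x)|\ge\frac12$ for all $|x|\le x_0$.
\end{lemma}

\begin{proof}
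In a lattice approximation, the joint density of the field and its two boundary values is
log-supermodular. This property passes to marginals \cite{KR} and to the continuum limit.
So $k$ is log-supermodular. It is also invariant under shifting both variables by $2\pi$. Hence
\[
\varrho(\xi,\xi')=\frac{k(\xi+2\pi,\xi')}{k(\xi,\xi')}=\frac{k(\xi,\xi'-2\pi)}{k(\xi,\xi')}
\]
is nondecreasing in $\xi'$ and nonincreasing in $\xi$. For $\xi'\in[0,2\pi]$, it lies between
$\varrho(\xi,0)$ and $\varrho(\xi-2\pi,0)$. Let $m$ be a point where $\varrho(\cdot,0)$ crosses $1$.

Let $J$ be an independent uniform variable on $[0,2\pi]$. Given $\xi'$, the derivative of the density
of $\xi-J$ has the sign of $\varrho-1$. So this density is unimodal, with a mode in $[m,m+2\pi]$.
By Khinchin's theorem, a unimodal variable is its mode plus $J'W$, where $J'$ is uniform on $[0,1]$
and independent of $W$. Thus $\xi-\xi'$ can be coupled to within a bounded distance of $m+J'W$, and
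\[
\psi(x)=e^{ixm}\,\mathbf E[e^{ixJ'W}]+O(|x|),\qquad
|\mathbf E[e^{ixJ'W}]|\le\mathbf E\Big|\frac{\sin(xW/2)}{xW/2}\Big| .
\]
As $\eta\to0$, the hypothesis forces $x_0W\to0$ in probability. The claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p:thin}}

Write $G=G_{1/\tau}$, and let $a=x+iy$ with $|x|\le2\omega$ and $|y|\le\tau^K$. Errors $o(1)$ refer to
$\tau\to\infty$, and they are uniform in $a$ and $d$.

\step{Reduction to constant boundary values}
On the symmetric spindle, $\mathcal G_d(a)=\avg{\cV_a\cV'_{-a}}$ tends to $G(a)^2$ as $d\to\infty$.
Put $S=\tau^{3/2}$. Let $\nu$ be the measure with the activity set to zero outside $[-S,T+S]$.
Let $X=\bar\phi(-2S)-\bar\phi(T+2S)$, and let $\nu_y$ be the probability measure proportional to $e^{-yX}\nu$.
Apply Lemma~\ref{l:tip} at $-S$ and at $T+S$, where $U\le C\tau e^{-\sqrt\tau}$.
Under $\nu$, the increments of $\bar\phi$ outside $[-S,T+S]$ are independent Gaussians. This gives
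\[
e^{-4ga^2S}\mathcal G_d(a)=\nu(e^{iaX})+o(1)\,\nu(e^{-yX}).
\]
Since $x^2S=o(1)$, it follows that
\begin{equation}\label{e:char}
|\nu_y(e^{ixX})|=\frac{|\mathcal G_d(x+iy)|}{\mathcal G_d(iy)}+o(1).
\end{equation}

Now impose $\phi^\perp=0$ on the rings $-2S$ and $T+2S$. This multiplies the joint law of $X$ and of the
field on $[-S,T+S]$ by a constant times $e^{-\mathcal Q}$. In terms of the Fourier modes on a ring,
\[
\mathcal Q=\frac\pi\beta\sum_{n\ne0}|n|\big(\coth(|n|S)-1\big)\big(|\hat\phi_n(-S)|^2+|\hat\phi_n(T+S)|^2\big).
\]
Under $\nu$, the modes are uniformly sub-Gaussian by Lemma~\ref{l:cor}. By Proposition~\ref{p:scr}, the
relative entropy of $\nu_y$ with respect to $\nu$ is at most $\log\nu(e^{-2yX})\le\tau^{C_K}$.
The entropy inequality gives $\nu_y(\mathcal Q)\le Ce^{-S}\tau^{C_K}=o(1)$.
So \eqref{e:char} holds with $|\psi(x)|$ on the left, where $\psi$ is as in Lemma~\ref{l:uni}.

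\step{Absence of zeros}
By Theorem~\ref{t:refl}, $G(2\omega+iy)=R(\omega+iy)G(iy)$. Since $|R(iy)|=1$, Stirling's formula gives
$|R(\omega+iy)|=1+O(\omega\log(2+|y|))=1+o(1)$. Thus $|\psi(2\omega)|\ge1-\eta$ if $\tau$ is large and then
$d$ is large. By Lemma~\ref{l:uni} and \eqref{e:char}, $G$ has no zeros in $|x|\le2\omega$, $|y|\le\tau^K$.

\step{Conclusion}
The function $L=\log(G/G^*_{1/\tau})$ is therefore analytic in $|\im a|\le\tau^K$, after periodic extension.
It is even, real on the real axis, $2\omega$-periodic, and zero at $0$. By Proposition~\ref{p:fact}(i) and
\eqref{e:Gstar}, $\re L\le M=\tau^{C_K}$. Write $L(a)=\sum_{n\ge0}c_n\cos(\pi na/\omega)$.
The Fourier coefficients of the nonnegative function $M-\re L$ on the line $\im a=\tau^K$ give
\[
|c_n|\cosh(\pi n\tau^K/\omega)\le2(M-c_0)\qquad(n\ge1).
\]
Since $c_0=-\sum_{n\ge1}c_n$, we get $\sum_n|c_n|\le CMe^{-\pi\tau^K/\omega}\le e^{-\tau^K}$. \qed

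\section{Continuation in the cone angle}\label{s:cont}

We do not know a priori that $G_{1/\tau}(a)$ is analytic in $\tau$. We show instead that its square is well
approximated by ratios of bounded analytic functions. Fix $\tau_0>0$ and $a\in[-\frac14,\frac14]$.

\begin{proposition}\label{p:approx}
For every $d\ge1$, there are analytic functions $A_d,B_d$ on $\{\re\tau>0\}$ with
$|A_d|,|B_d|\le e^{C|\tau|}$, such that for real $\tau\ge\tau_0$,
\[
B_d(\tau)\ge e^{-Cd/\tau-C\tau},\qquad
\Big|\frac{A_d(\tau)}{B_d(\tau)}-G_{1/\tau}(a)^2\Big|\le e^{C\tau-\delta d}.
\]
\end{proposition}

\begin{lemma}\label{l:quasi}
Let $h$ be a function on $[\tau_0,\infty)$. For $d\ge1$, let $B_d,D_d$ be analytic and bounded by
$e^{C|\tau|}$ on $\{|\arg\tau|<\frac\pi4,\ |\tau|>\frac12\tau_0\}$. Suppose that, for real $\tau\ge\tau_0$,
\[
|B_d|\ge e^{-Cd/\tau-C\tau},\qquad |D_d/B_d-h|\le e^{C\tau-\delta d}.
\]
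If $h(\tau)=O(e^{-\tau^K})$ as $\tau\to\infty$ for every $K$, then $h\equiv0$.
\end{lemma}

\subsection{Transfer operators -- proof of Proposition~\ref{p:approx}}

For a constant $\zeta\ge0$, let $V_t$ be the interaction with activity $\zeta\1_{[0,t]}$.
On the $L^2$ space of the free field on a ring, define operators $\mathsf K_t$ by
\[
(F,\mathsf K_tF')=\E\big[\overline{F(\phi(0,\cdot))}\,e^{ia(\bar\phi(0)-\bar\phi(t))}e^{V_t}F'(\phi(t,\cdot))\big].
\]
Conditioning on both rings and using Appendix~\ref{a:mom} shows that they are locally bounded.
By the Markov property and reflection symmetry, they form a strongly continuous self-adjoint semigroup.
Let $P(\zeta)=\lim_{t\to\infty}t^{-1}\log\E[e^{V_t}]\ge0$. We claim that
\begin{equation}\label{e:norm}
\|\mathsf K_t\|\le e^{tP(\zeta)},\qquad\text{and}\qquad
\|\mathsf K_t\|\le e^{t(C\zeta-ga^2)}\quad\text{if }\zeta\le1 .
\end{equation}
By the spectral theorem, it suffices to bound the growth rate of $(F,\mathsf K_tF)$ on the total set
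$F=e^{ik\bar\phi+i\phi^\perp(h)}$, with $k\in\Z$ and $h$ smooth. The first bound follows from $|F|=1$.
For the second, expand $e^{V_t}$. All terms are nonnegative, and the ring averages contribute at most
$e^{-ga^2t}$, because $|a+n|\ge|a|$ for integers $n$. Thus
$(F,\mathsf K_tF)\le e^{-ga^2t}\E[e^{V_t(\phi^\perp)}]$, and Lemma~\ref{l:mom} applies.

\step{Definition and upper bound}
Let $z$ be the activity of the symmetric spindle, so $T=2d\tau$. Let $\tilde z$ be its restriction to
$[-d\tau,3d\tau]$, with interaction $\tilde V$. Put
\[
A_d(\tau)=e^{2ga^2d\tau}\,\E\big[e^{ia(\bar\phi(-d\tau)-\bar\phi(3d\tau))}e^{\tilde V}\big]\,e^{-\int P(\tilde z(t))\,dt},
\]
and let $B_d$ be the same with $a=0$. Proposition~\ref{p:fact}(ii) gives the bound on $A_d/B_d$.

The activity $\tilde z$ is a fixed function of $t/\tau$. Approximate it by a step function. The expectation
is then a matrix element of a product of operators $\mathsf K_{s\tau}$. These extend analytically to
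$\re\tau>0$, with $\|\mathsf K_{s\tau}\|=\|\mathsf K_{s\re\tau}\|$. Use the first bound in \eqref{e:norm} on
$[0,T]$, and the second on the two tails, whose total length is $2d\tau$. By Vitali's theorem,
$A_d$ and $B_d$ extend analytically, and they are bounded by $e^{C\re\tau}$.

\step{Lower bound}
The computation leading to \eqref{e:weight}, with $p_0=0$ and without the half charge, gives
\[
Z[z^2,1]=e^{d/(2g\tau)}\avg{\cV_\omega\cV'_\omega}\,Z[z,z]\le e^{Cd/\tau+C\tau}Z[\tilde z,\tilde z].
\]
The inequality is Lemma~\ref{l:tip}, and all activities refer to the cylinder. For a function $\zeta(t)$,
put $\Psi[\zeta]=\log Z[\zeta,1]$. This is increasing in $\zeta$, and the last display shows that it is finite for
compactly supported activities. It remains to prove that $\Psi[z^2]\ge\int P(z(t))\,dt$.

Let $J$ be an interval and let $0\le m<m'$. If $\zeta=m$ on $J$, let $\partial_J[\zeta]$ be the increase of
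$\Psi$ when $\zeta$ is raised to $m'$ on $J$. By Proposition~\ref{p:rep} and monotone convergence,
$\partial_J[\zeta]$ is nonincreasing in the values of $\zeta$ outside $J$. In particular, $\Psi$ is subadditive
over disjoint intervals, so $\Pi(m)=\lim_{t\to\infty}t^{-1}\Psi[m\1_{[0,t]}]$ exists. Restricting the
negative charges to $[0,t]$ and using neutrality gives $\Pi(m)\ge P(\sqrt m)$.

Suppose in addition that $\zeta\le m$ has compact support. Raise $m\1_{[0,n|J|]}$ to $m'\1_{[0,n|J|]}$,
one translate of $J$ at a time. All but boundedly many increments are at most $\partial_J[\zeta]$, and the
others are at most $\partial_J[m\1_J]$. Letting $n\to\infty$ gives
\[
\partial_J[\zeta]\ge|J|\,(\Pi(m')-\Pi(m)).
\]
The superlevel sets of $z^2$ are intervals. Build a staircase $\zeta\le z^2$ from them, layer by layer. Then
$\Psi[z^2]\ge\int\Pi(\zeta)\,dt\ge\int P(\sqrt\zeta)\,dt$. Since $P$ is continuous, refining the staircase completes the proof. \qed

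\subsection{Quasianalyticity -- proof of Lemma~\ref{l:quasi}}

\step{Vanishing on an interval}
Consider the region $\{|\arg w|<\frac\pi4,\ \tau/4<|w|<4\tau\}$. By the two-constants theorem, there is an
absolute $\vartheta\in(0,1)$ with the following property. An analytic function bounded by $1$ on this region and
by $\epsilon$ on $[\tau,2\tau]$ is bounded by $\epsilon^\vartheta$ on $[\tau/2,\tau]$.

Suppose that $|h|\le e^{-M}$ on $[\tau,2\tau]$, and take $d=M/\delta$. Then $|D_d|\le e^{C\tau-M}$ on this
interval. So on $[\tau/2,\tau]$,
\[
|h|\le e^{C\tau}\big(e^{-\vartheta M+CM/(\delta\tau)}+e^{-M}\big)\le e^{-\vartheta M/2},
\]
provided that $\tau\ge\tau_1$ and $M\ge\tau_1\tau$, for a large constant $\tau_1$.

Choose $K\ge2$ with $2^K\vartheta\ge4$. Start from $\tau=2^j\tau_1$ and $M=\tau^K$, with $j$ large, and iterate
$j$ times. Throughout, $M\ge2^j\tau_1^K$, so the conditions hold. Letting $j\to\infty$ gives $h=0$ on $[\tau_1,2\tau_1]$.

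\step{Propagation}
Let $J\subset[\tau_0,\infty)$ be a compact interval containing $[\tau_1,2\tau_1]$. On $J$, the function $h$ is a
uniform limit of continuous functions, and $d^{-1}\log|B_d|\ge-C_1$. Define
\[
u_d=\max\{d^{-1}\log|B_d|,-C_1\},\qquad v_d=\max\{d^{-1}\log|D_d|,-C_1-\delta\}.
\]
These functions are continuous, subharmonic, and uniformly bounded near $J$. By Caccioppoli's
inequality, they are bounded in $H^1$ on a smaller neighborhood. So their restrictions are bounded
in $H^{1/2}(J)$, and the same holds for $\min\{u_d-v_d,\delta\}$.

As $d\to\infty$, this last function tends to $0$ where $h\ne0$ and to $\delta$ where $h=0$. By Fatou's lemma,
\[
\int_{J\cap\{h=0\}}\int_{J\cap\{h\ne0\}}\frac{ds\,dt}{|s-t|^2}<\infty .
\]
This forces one of the two sets to be null \cite{Bre}. The first contains an interval, and the second
is relatively open. Hence $h=0$ on $J$. \qed

\section{Proof of main results}\label{s:main}

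\subsection{Proof of Theorem~\ref{t:cone}}

Fix $a\in[-\frac14,\frac14]$, and put
\[
h(\tau)=G_{1/\tau}(a)^2-G^*_{1/\tau}(a)^2,\qquad D_d=A_d-G^*_{1/\tau}(a)^2B_d .
\]
Propositions~\ref{p:thin} and~\ref{p:approx}, together with \eqref{e:Gstar}, verify the hypotheses of
Lemma~\ref{l:quasi}. Since $\tau_0$ is arbitrary, $h\equiv0$ on $(0,\infty)$. Both amplitudes are positive, so
$G_\kappa=G^*_\kappa$ on $[-\frac14,\frac14]$. By analyticity in $a$, they agree on the whole strip. \qed

\subsection{Proof of Proposition~\ref{p:measure}}

By scaling, we may take $z=1$. The bound \eqref{e:ring} with $\kappa=2-g$ is uniform in the volume, and it
gives the convergence. For fixed $x$, the variance of $\varphi_R(x)-\varphi_R(0)$ tends to $0$, already for
the free field. Euclidean invariance and symmetry are therefore inherited from the measure modulo constants.

For mixing, let $f_1,f_2\in C_c^\infty$, and translate $f_2$ by $x$. Take for $u$ and $v$ smooth bumps of radius
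$|x|/4$ about $0$ and $x$. By Proposition~\ref{p:scr}, $\Phi(u)$ and $\Phi(v)$ have variance $O(|x|^{-\delta})$.
By Lemma~\ref{l:cor}, $\avg{e^{i\Phi(\lambda f_1+\lambda'f_2)}}\ge c$. As in Step~2 of the proof of
Proposition~\ref{p:fact}, $\avg{e^{i\Phi(f_1)}e^{i\Phi(f_2)}}$ factorizes as $|x|\to\infty$, uniformly in large volumes.
Every smeared field is an $L^2$ limit of variables $\Phi(f)$ with $f\in C_c^\infty$. So the exponentials
$e^{i\Phi(f)}$ span a dense subspace of $L^2$, and mixing follows. \qed

\subsection{Proof of Theorem~\ref{t:LZ} and Corollary~\ref{c:two}}

Both sides of \eqref{e:LZ} scale as $z^{ga^2/(2-g)}$, so let $z=1$ and $\kappa=2-g$. With $\epsilon=e^{-S}$,
\[
\epsilon^{-ga^2}\avg{e^{ia\phi_\epsilon(0)}}_{\SG(\beta,1)}
=\lim_{s\to\infty}\lim_{d\to\infty}e^{ga^2S}\avg{e^{ia(\bar\phi(-S)-\bar\phi(s))}}_{e^{\kappa t}\1_{t\le d/\kappa}} .
\]
By Lemma~\ref{l:tip} and \eqref{e:ring}, the limit $S\to\infty$ is uniform in $s$ and $d$. For the same reasons,
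replacing $s$ by $d/\kappa$ costs $o(1)$ as $s\to\infty$, uniformly in $d$. So the one-point function is $G_{2-g}(a)$.

For this $\kappa$ we have $\frac12+\omega=1/g$ and
\[
\frac{\coth\gamma t-\coth t}{\sinh((2-g)t)}=\frac1{2\sinh(\gamma t)\sinh(t)\cosh((1-\gamma)t)} .
\]
With $a=\alpha/\sqrt g$, formula \eqref{e:cone} becomes \eqref{e:LZ}.

For the corollary, apply Lemma~\ref{l:tip} in the unit disks about $0$ and $x$. It shows that the limit
$\epsilon\to0$ defining the two-point function is uniform in $|x|\ge3$ and in the volume. For fixed
$\epsilon$, the two-point function factorizes as $|x|\to\infty$ by mixing. \qed

\appendix

\section{Exponential moments}\label{a:mom}

The following estimate is standard for $g<1$. We use the martingale argument of \cite{LRV}.

\begin{lemma}\label{l:mom}
Consider the free field on the cylinder, or on a half-infinite or finite cylinder with Dirichlet
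boundary conditions. Let $u\ge0$ and $u_j=\sup_{[j,j+1]}u$. Then
\[
\E\exp\Big(2\int u\,\wick{\cos\phi^\perp}\Big)\le\exp\Big(C\sum_j(u_j+u_j^2)\Big).
\]
\end{lemma}

\begin{proof}
The covariance is $\beta\int_0^\infty p_s^\perp\,ds$, where $p_s^\perp$ is the heat kernel with its ring average
removed. Reveal the field from large $s$ to small $s$. The interaction is the terminal value of the
continuous martingale $2\int u\,w_s\cos\phi_s^\perp$. With $D(x)$ the distance to the boundary,
\[
w_s(x)\le C(1\wedge\sqrt s\wedge D(x))^{-g},\qquad
\int|p_s^\perp(x,y)|\,dy\le Ce^{-s}\Big(1\wedge\frac{D(x)}{\sqrt s}\Big).
\]
The mean is at most $C\int u(1+D^{-g})$. By Schur's test, the quadratic variation is at most
\[
C\int_0^\infty ds\int u^2w_s^2\,e^{-s}\Big(1\wedge\frac D{\sqrt s}\Big)\,dx
\le C\int u^2\big(1+(1\wedge D)^{1-2g}\big)\,dx .
\]
This bound is deterministic, and the claim follows.
\end{proof}

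The same argument applies to the full Dirichlet field on a rectangle or a finite cylinder, uniformly
in a real shift of the field, and to its lattice approximations. The Neumann and whole-space fields are
locally Dirichlet fields plus independent real shifts. This gives the Gaussian tails used in
Section~\ref{s:back}, and it justifies expanding $e^V$ and removing regularizations term by term.

\section{The complex Dixon--Anderson identity -- proof of \eqref{e:DA}}\label{a:DA}

Let $N=n+k+1$. The map from $y$ to the monic polynomial $\mathsf P$ with zeros $y_i$ sends $\mu_n$ to $\pi^{-n}$
times Lebesgue measure on the coefficients. Write
\[
|\mathsf P(t_j)|^{-2b_j}=\frac1{\Gamma(b_j)}\int_0^\infty\lambda_j^{b_j}e^{-\lambda_j|\mathsf P(t_j)|^2}\frac{d\lambda_j}{\lambda_j}.
\]
The Gaussian integral over $\mathsf P$ equals $W_n^{-1}e^{-W_{n+1}/W_n}$, where
$W_r(\lambda)=\sum_{|A|=r}|\Delta(t_A)|^2\prod_{j\in A}\lambda_j$ is a Gram determinant.
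Integrate over the overall scale of $\lambda$. The left-hand side of \eqref{e:DA} becomes
\[
\frac{\Gamma(1-b_\infty)}{\prod_j\Gamma(b_j)}\int\prod_j\lambda_j^{b_j}\;W_n^{-b_\infty}W_{n+1}^{b_\infty-1},
\]
with the Haar measure on $(0,\infty)^N$ modulo scaling. Now substitute
$\lambda_j=(\lambda'_j)^{-1}\prod_{i\ne j}|t_i-t_j|^{-2}$. Then
\[
W_r(\lambda)=|\Delta(t)|^{-2}\,W_{N-r}(\lambda')\prod_j(\lambda'_j)^{-1}.
\]
The integral turns into $\prod_{i<j}|t_i-t_j|^{2-2b_i-2b_j}$ times the same integral with $(n,b)$ replaced by
$(k,1-b)$. Comparing the prefactors gives \eqref{e:DA}. \qed

\end{document}
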